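\documentclass[12pt]{amsart}
\usepackage[margin=.85in]{geometry}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{const}[thm]{Construction}
\newtheorem{defi}[thm]{Definition}
\newtheorem{nota}[thm]{Notation}
\numberwithin{equation}{section}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\dra}{\dashrightarrow}

\title{Hurwitz cycles and rational maps between moduli spaces of curves.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This article applies one-dimensional cycles of discrete admissible covers to the birational geometry of moduli spaces of curves. We push two such cycles forward through the source map and obtain a covering family of curves in $\Mb_g$ that meets every divisor of $\cM_g$ in at least a fixed multiple of its total genus, uniformly in $g$. Together with the recent theorem of Bakker and Grushevsky on slopes, this prevents a dominant rational map between moduli spaces from sending a divisor to the boundary. We obtain the following result: \emph{For all sufficiently large $h$, and for arbitrary $g$, $n$ and $m$, every dominant rational map $\cM_{g,n}\dra\cM_{h,m}$ is given by forgetting and relabeling marked points.} In particular $\cM_h$ has no birational automorphism other than the identity, and the function field of $\cM_{h,m}$ determines $h$ and $m$.
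\end{abstract}

\maketitle

\section{Introduction}

This project starts from the rigidity of moduli spaces of curves. Royden \cite{Roy} showed that the automorphisms of Teichm\"uller space come from mapping classes. Gibney, Keel and Morrison \cite{GKM} classified the fibrations of $\Mb_{g,n}$, and Massarenti \cite{Mas} its automorphisms. Antonakoudis, Aramayona and Souto \cite{AAS} showed that a non-constant holomorphic map of orbifolds $\cM_{g,n}\to\cM_{h,m}$ is forgetful when $g\geq6$ and $h\leq 2g-2$. All of these results concern maps that are defined everywhere.

For rational maps such statements fail in low genus, where the moduli spaces are rational. For $g\geq24$ the space $\cM_g$ is of general type \cite{HMu,EH}, so its group of birational automorphisms is finite. We are not aware of any genus in this range for which the group has been determined, nor of an argument that $\cM_{g+1}$ and $\cM_{g,3}$, which have the same dimension, are not birational. We settle these questions in large genus. Namely, we show in Theorem \ref{thm: main} that \emph{there is an $h_0$ such that for $h\geq h_0$ every dominant rational map $\cM_{g,n}\dra\cM_{h,m}$ is forgetful}. No condition is imposed on $g$, $n$ or $m$.

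The difficulty is that a rational map may send a divisor $E$ into the boundary. Bakker and Grushevsky \cite{BG} have proved that the slope of $\Mb_h$ tends to zero. This provides pluricanonical forms on the target whose pullbacks vanish to high order along any such $E$. To reach a contradiction we restrict these forms to curves that cover the source, and so we need curves that meet $E$ often in comparison with their genus, whatever $E$ may be.

We find them among Hurwitz cycles that resemble those of Robayo Bargans \cite{Rob}. There, discrete admissible covers are weighted by Hurwitz numbers and the resulting cycle is pushed forward through the source map, which divides the length of each edge by its weight. In loc.\ cit.\ this is applied to a cycle of top dimension and yields the Catalan numbers. We use cycles of dimension one, which yield intersection numbers. Our first cycle produces a loop of length $\frac1a+\frac1{d-a}$ for each $0<a<d$. The resulting harmonic sum bounds the boundary coefficient of $E$. With this bound in hand, our second cycle gives the required curves.

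The paper is organized as follows. Section 2 collects the results that we quote, a lemma on divisors, and some estimates for factorizations of a long cycle. In section 3 we construct the two cycles and compute their degrees. In section 4 we prove the main theorem, postponing a local lemma until after its corollaries, and we close by comparing our results with earlier work.

\section{Preliminaries}

We work over $\mathbb{C}$. Moduli spaces are regarded as stacks, and a rational map between them means a rational map of coarse spaces. A map $\cM_{g,n}\dra\cM_{h,m}$ is \emph{forgetful} if $g=h$ and it is induced by an injection $\{1,\dots,m\}\to\{1,\dots,n\}$.

\subsection{Divisors on moduli spaces.}
We use the classes $\lambda$, $\psi_i$, $\kappa=\kappa_1$ and $\delta=\sum\delta_i$, where $\delta_0$ counts non-separating nodes. Recall Mumford's relation $12\lambda=\kappa-\sum\psi_i+\delta$. The bundle $\Omega_{\Mb_g}(\log\delta)$ has fiber $H^0(C,\omega_C^2)$ at $C$ and determinant $13\lambda-\delta$.

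For $g\geq3$ the Picard group of $\cM_{g,n}$ is generated by $\lambda$ and the $\psi_i$ \cite{AC}. If $E\subset\cM_g$ is a prime divisor, its closure has class
\begin{equation}\label{eq: class}
\overline{E}=\alpha\lambda-\textstyle\sum_i\beta_i\delta_i,\qquad \alpha\in\mathbb{Z}_{\geq1},\quad\beta_i\geq0
\end{equation}
(see \cite{HMo} for the signs).

Let $\cC^n_g$ be the $n$th fiber power of the universal curve over $\cM_g$, so that $\cM_{g,n}$ is the complement of the diagonals. An \emph{$i$th fiber} is a curve in $\cC_g^n$ along which only the $i$th point moves.

\begin{lem}\label{lem: degree}
Let $g\geq3$, and let $D\subset\cC_g^n$ be a prime divisor of positive degree $e$ on the $i$th fibers. Then $D$ is a diagonal or $e\geq g-1$.
\end{lem}
\begin{proof}
On a general $i$th fiber $C$, the divisor $D$ cuts out an effective divisor in a class $L=cK_C+P-Q$. Here $c\in\mathbb{Z}$, and $P$, $Q$ are effective with disjoint supports contained in the other marked points. These points are general, so in characteristic zero
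\[
h^0(L)=\max\{0,h^0(cK_C+P)-\deg Q\},\qquad h^1(cK_C+P)=\max\{0,h^0((1-c)K_C)-\deg P\}.
\]
Suppose $e\leq g-2$. If $h^1(cK_C+P)=0$, then $h^0(L)=\max\{0,e-g+1\}=0$, which is absurd. Hence $h^1(cK_C+P)>0$ and $c\leq1$. If $c=1$, then $P=0$ and $h^0(L)=\max\{0,e-g+2\}=0$. If $c<0$, Riemann--Roch gives $h^0(cK_C+P)=0$. So $c=0$ and $h^0(P)=1$. This forces $Q=0$ and $D|_C=P$, so $D$ is a diagonal.
\end{proof}

\subsection{Three theorems that we quote.}

\begin{thm}[Bakker--Grushevsky \cite{BG}]\label{thm: BG}
Let $s>0$ be rational. For all sufficiently large $h$, a positive multiple of $s\lambda-\delta$ is effective on $\Mb_h$.
\end{thm}

In fact they prove that the infimum of such $s$ has order $(\log h)^{-2}$.

\begin{thm}[Antonakoudis--Aramayona--Souto \cite{AAS}]\label{thm: AAS}
Let $g\geq6$ and $h\leq2g-2$. Suppose that $\cM_{g,n}\to\cM_h$ is induced by a non-constant holomorphic map of Teichm\"uller spaces, equivariant for a homomorphism of mapping class groups. Then it is forgetful.
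\end{thm}

\begin{thm}[Parshin--Arakelov \cite{Ara}]\label{thm: PA}
Let $C$ be a smooth projective curve, $\Sigma\subset C$ a finite set, and $h\geq2$. There are finitely many non-isotrivial families of smooth genus-$h$ curves over $C\setminus\Sigma$.
\end{thm}

\subsection{Factorizations of a long cycle.}

\begin{nota}\label{nota: standing}
Let $g\geq4$, $d=g+1$ and $r=3g$. Fix a $d$-cycle $c\in S_d$. Let $N_k$ be the number of $k$-tuples of transpositions with $c\tau_1\cdots\tau_k=1$, and let $\cF$ be the set of these tuples for $k=r$. Put $\rho=N_{r-2}/N_r$. Let $p_1$ and $p_3$ be the proportions of tuples in $\cF$ for which $\tau_1\tau_2$ is the identity and a $3$-cycle, respectively.
\end{nota}

\begin{lem}\label{lem: counts}
The following hold:
\[
\frac{24}{d^2r(r-1)}\leq\rho\leq\binom d2^{-2},\qquad p_1\leq\frac{2}{g^2},\qquad \frac3d\leq p_3\leq\frac4d.
\]
\end{lem}
\begin{proof}
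Only hook representations have non-zero character at $c$. Thus the coefficient of $c^{-1}$ in a central element of $\mathbb{C}[S_d]$ is $\frac1{d!}\sum_L(-1)^L\binom{d-1}{L}z_L$, where $z_L$ is the scalar by which the element acts on the hook with leg length $L$. The sum of all transpositions acts by the sum of the contents, which is $x_L=d(d-1-2L)/2$. Partial fractions give the classical formula (compare \cite{SSV})
\[
\sum_kN_ky^k=d^{d-2}y^{d-1}\prod_{x_L>0}(1-x_L^2y^2)^{-1}.
\]
So $N_{d-1+2j}=d^{d-2}u_j$, where $u_j$ is the $j$th complete symmetric polynomial in the $q=\lfloor d/2\rfloor$ numbers $y_L=x_L^2$ with $x_L>0$. The largest of these is $y_0=\binom d2^2$, so $u_g\geq y_0u_{g-1}$. On the other hand, summing over the monomials $y^{\mathbf m}$ of degree $g-1$,
\[
gu_g=\sum_{\mathbf m}\sum_L(m_L+1)y_Ly^{\mathbf m}\leq(g-1+q)y_0u_{g-1}\leq\frac{3g-1}2y_0u_{g-1}.
\]
As $\rho=u_{g-1}/u_g$, this proves the bounds for $\rho$. The bound for $p_1=\binom d2\rho$ follows.

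The sum of all $3$-cycles acts by the sum of the squared contents minus $\binom d2$, that is, by $x_L^2/d+d(d-1)(d-5)/12$. A $3$-cycle is a product of two transpositions in three ways. Hence $p_3=3/d+\rho\,d(d-1)(d-5)/4$, and the last claim follows.
\end{proof}

\begin{lem}\label{lem: transitive}
Let $\sigma\in S_d$ have exactly two cycles, of lengths $a$ and $d-a$. The number of $(r-1)$-tuples of transpositions that have product $\sigma$ and generate a transitive group is at least
\[
\frac{(r-1)\,a(d-a)\,N_{r-2}}{7a}.
\]
\end{lem}
\begin{proof}
Consider all $(r-1)$-tuples with product $\sigma$. Deleting $\tau_j$ changes the product to $\sigma\tau_j'$, where $\tau_j'$ is the conjugate of $\tau_j$ by the product of the later factors. Let $X$ be the number of indices $j$ such that $\tau'_j$ joins the two cycles of $\sigma$. A tuple with $X\geq1$ is transitive.

Replacing $\tau_j$ by a last factor $\tau_j'$ is a bijection on our tuples. There are $a(d-a)$ joining transpositions $\tau'$, and $\sigma\tau'$ is a $d$-cycle for each. Summing over all tuples, we get $\sum X=(r-1)a(d-a)N_{r-2}$.

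For $i<j$, move $\tau_j$ to the last position in this way, and then move $\tau_i$ to the position before it. The new tuple ends in $(\tau,\tau')$, with $\tau'=\tau_j'$ and $\tau'\tau\tau'=\tau_i'$. Fix a joining $\tau'$. The factorizations of the $d$-cycle $\sigma\tau'$ are permuted by conjugation with $\sigma\tau'$, so $\tau$ moves any given point in a proportion $2/d$ of them. Hence $\tau'\tau\tau'$ joins the two cycles in a proportion at most $2a/d$. Therefore
\[
\sum X(X-1)\leq(r-2)\frac{2a}{d}\sum X\leq6a\sum X.
\]
By Cauchy--Schwarz, the number of tuples with $X\geq1$ is at least $(\sum X)^2/\sum X^2\geq\sum X/(7a)$.
\end{proof}

\section{One-dimensional cycles of discrete admissible covers.}

We keep Notation \ref{nota: standing}. In this section we attach weighted covers to a curve in $\Mb_{0,r+1}$ and push them forward through the source map. We then carry out the computation for two curves.

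\subsection{Weights and the source map.}
Let $\cH$ be the Hurwitz space of degree-$d$ covers of $\mathbb{P}^1$ that are totally ramified over $b_0$ and simply ramified over $b_1,\dots,b_r$. The source curves have genus $g$, and the covers have no automorphisms. The map $\cH\to\cM_{0,r+1}$ is finite \'etale of degree $N=N_r/d$, and its sheets are the orbits of $\langle c\rangle$ on $\cF$.

\begin{lem}\label{lem: dominant}
Every component of $\cH$ dominates $\cM_g$.
\end{lem}
\begin{proof}
The braid group acts transitively on $\cF$ \cite{Klu}, so the quotient of $\cH$ obtained by unordering $b_1,\dots,b_r$ is irreducible. A general pointed curve $(C,x)$ has a function whose only pole is at $x$ and has order $g+1$. Covers with a total ramification point and fewer than $r$ other branch points depend on fewer than $3g-2=\dim\cM_{g,1}$ parameters. Hence this function belongs to $\cH$.
\end{proof}

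\begin{const}\label{const: weights}
Let $\Delta_{ij}\subset\Mb_{0,r+1}$, for $0\leq i<j\leq r$, be the divisor along which $b_i$ and $b_j$ collide. Near a general point of $\Delta_{ij}$, choose generators of the fundamental group so that the loops around $b_i$ and $b_j$ are consecutive. Their monodromies are then $c,\tau_1$ if $i=0$, and $\tau_1,\tau_2$ otherwise.

Each tuple in $\cF$ determines a discrete admissible cover $\pi$ of the tree with one edge. The edges $e$ of its source graph are the cycles of the product of these two monodromies, and the weight $d_\pi(e)$ is the length of the cycle. The vertices are the orbits of the monodromy groups on the two sides. Let $w_{ij}(\pi)$ be the proportion of tuples that determine $\pi$.

When the target edge has length $1$, the source map gives $e$ the length $1/d_\pi(e)$ (see \cite{CMR,Rob}). We let $\ell(\pi)$ be the total length of the source graph, and $\ell_0(\pi)$ the total length of its non-separating edges.
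\end{const}

Let $Z\subset\Mb_{0,r+1}$ be a smooth rational curve that meets the boundary transversally, and only at points of the $\Delta_{ij}$ where the curve has one node. Let $B$ be the smooth projective model of its preimage in $\cH$. It may be disconnected, and it maps to the coarse space of $\Mb_g$.

\begin{prop}\label{prop: degrees}
Put $t_0=d-1/d$ and $t_j=3/2$ for $j\geq1$. Then
\begin{align}
\delta_0\cdot B&=N\sum_{i<j}(Z\cdot\Delta_{ij})\sum_\pi w_{ij}(\pi)\ell_0(\pi),\label{eq: delta}\\
12\lambda\cdot B&=N\sum_it_i(Z\cdot\psi_i)-N\sum_{i<j}(Z\cdot\Delta_{ij})\sum_\pi w_{ij}(\pi)\bigl(d-\ell(\pi)\bigr).\label{eq: lambda}
\end{align}
\end{prop}
\begin{proof}
After a finite base change, $B$ carries a family of admissible covers in which all preimages of the $b_i$ are marked. Its source is a family of stable pointed curves. We divide all degrees by the degree of the base change.

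The smoothing parameter of a target node is the $d_\pi(e)$th power of that of a source node $e$ above it. This gives \eqref{eq: delta}, and the same formula with $\ell$ in place of $\ell_0$ for the total boundary degree of the pointed source.

The log canonical bundle of the source is pulled back from the target. So the $\kappa$ class of the source is $d$ times that of the target, which is $\sum\psi_i-\delta$. A marked point of ramification index $e$ over $b_i$ has cotangent class $\psi_i/e$, and these classes add up to $(d-t_i)\psi_i$. Substituting in Mumford's relation gives \eqref{eq: lambda}.
\end{proof}

\subsection{Moving the total ramification point.}

\begin{prop}\label{prop: log}
For every prime divisor $E\subset\cM_g$, the coefficients in \eqref{eq: class} satisfy $\beta_0\leq\alpha g/\log g$.
\end{prop}
\begin{proof}
Fix general $b_1,\dots,b_r$ and let $b_0$ move. The resulting curve $Z$ has $Z\cdot\psi_0=r-2$ and $Z\cdot\psi_j=Z\cdot\Delta_{0j}=1$ for $j\geq1$. It meets no other boundary divisor.

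The product $c\tau_1$ has two cycles, of lengths $a$ and $d-a$, so $\ell(\pi)=\frac1a+\frac1{d-a}\leq2$. By \eqref{eq: lambda},
\[
12\lambda\cdot B\leq N\Bigl(r\bigl(\tfrac32-\tfrac1d+2\bigr)-2\bigl(d-\tfrac1d\bigr)\Bigr)\leq12gN.
\]

If $\tau_2,\dots,\tau_r$ generate a transitive group, the two edges of the source form a loop, and $\ell_0(\pi)=d/(a(d-a))$. There are $d$ transpositions $\tau_1$ for each unordered pair $\{a,d-a\}$, except that there are $d/2$ when $a=d/2$. By \eqref{eq: delta} and Lemmas \ref{lem: transitive} and \ref{lem: counts},
\[
\delta_0\cdot B\geq Nr\sum_{a=1}^{d-1}\frac d2\cdot\frac{d}{a(d-a)}\cdot\frac{(r-1)a(d-a)\rho}{7a}\geq\frac{12}7N\sum_{a=1}^g\frac1a\geq N\log g.
\]

By Lemma \ref{lem: dominant}, no component of $B$ maps into $\overline E$ or into the boundary. Hence $0\leq\overline E\cdot B\leq\alpha gN-\beta_0N\log g$.
\end{proof}

\subsection{Moving along a line.}
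We now fix $b_0=\infty$ and let $b_j=v_j+v_j'z$, where $z\in\mathbb{P}^1$ and the $v_j,v_j'$ are general. Let $Z$ and $B$ be the corresponding curves. We write $B_1,B_2,\dots$ for the connected components of $B$.

\begin{prop}\label{prop: line}
For all sufficiently large $g$ the following hold.
\begin{enumerate}
\item $B$ maps to the stack $\Mb_g$, and all curves in the resulting family are irreducible.
\item $\sum_s\bigl(2g(B_s)+\delta\cdot B_s+3\kappa\cdot B_s\bigr)\leq22gN$.
\item $\overline E\cdot B\geq gN/24$ for every prime divisor $E\subset\cM_g$.
\end{enumerate}
\end{prop}
\begin{proof}
The curve $Z$ meets each $\Delta_{ij}$ with $1\leq i<j$ once, and it meets no other boundary divisor. The usual boundary expressions for $\psi$ classes give $Z\cdot\psi_0=1$ and $Z\cdot\psi_j=r-2$.

The local monodromy of $B\to Z$ at a collision conjugates $(\tau_1,\tau_2)$ by $\tau_1\tau_2$ and fixes the other entries. It fixes the tuple if $\tau_1$ and $\tau_2$ commute, and otherwise it has an orbit of size $3$. The three tuples then give distinct sheets, because a power of $c$ that commutes with the transposition $\tau_3$ has order at most $2$.

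Consider a small disc around the colliding points. Its preimage consists of discs, together with one annulus if $\tau_1=\tau_2$. The monodromy of the family of curves around a point of $B$ is supported on this preimage, so it is a power of a Dehn twist. Hence stable reduction needs no base change. The complement of the preimage is connected, since $c$ is transitive. So the limit curve is smooth, or irreducible with one node. This proves (1), and shows that $\delta\cdot B=\delta_0\cdot B$.

By Riemann--Hurwitz, and since $B$ has at most $N$ components, Lemma \ref{lem: counts} gives
\[
\sum_s2g(B_s)\leq N\binom r2\frac23p_3\leq12gN.
\]
If $\tau_1=\tau_2$ then $\ell_0(\pi)=2$, and otherwise $\ell_0(\pi)=0$. Thus $\delta\cdot B=2N\binom r2p_1\leq18N$.

The number $d-\ell(\pi)$ is $0$, $8/3$ or $3$ according as $\tau_1\tau_2$ is trivial, a $3$-cycle, or a product of disjoint transpositions. So \eqref{eq: lambda} becomes
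\[
12\lambda\cdot B=N\Bigl(d-\frac1d-\frac{3r}2+\binom r2\Bigl(3p_1+\frac{p_3}3\Bigr)\Bigr).
\]
Lemma \ref{lem: counts} now gives
\[
(g-5)N\leq12\lambda\cdot B\leq\bigl(\tfrac52g+28\bigr)N.
\]
Hence $\kappa\cdot B\leq12\lambda\cdot B\leq3gN$ for $g\geq56$, and (2) follows. Finally, Proposition \ref{prop: log} gives
\[
\overline E\cdot B=\alpha\lambda\cdot B-\beta_0\delta_0\cdot B\geq\alpha N\Bigl(\frac{g-5}{12}-\frac{18g}{\log g}\Bigr).
\]
Since $\alpha\geq1$, this proves (3).
\end{proof}

\section{Rational maps between moduli spaces.}

In this section we write $p=3h-3$, with $h\geq3$. We first describe how pluricanonical forms detect the divisors along which a rational map degenerates. We then rule out such divisors by means of the curves of section 3.

\subsection{Degenerate divisors.}

\begin{defi}
Let $X$ be a smooth variety and $f\colon X\dra\cM_h$ a dominant rational map. A general curve of genus $h$ has no automorphisms, so $f$ determines a family of smooth curves over a dense open subset of $X$. A prime divisor $D\subset X$ is \emph{degenerate} if this family does not extend to a family of smooth curves over the generic point of $D$.
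\end{defi}

The definition is \'etale local, so it also applies to smooth Deligne--Mumford stacks. The same holds for the next lemma, whose proof we postpone to section \ref{ssec: local}.

\begin{lem}\label{lem: forms}
Let $T\geq1$ be an integer. For all sufficiently large $h$ there are $k\geq1$ and a non-zero rational $k$-canonical form $\eta$ on $\cM_h$ with the following property. For every dominant $f\colon X\dra\cM_h$ with $X$ smooth, $f^*\eta$ is a non-zero regular section of $(\Omega_X^p)^{\otimes k}$, and it vanishes to order at least $kT$ along every degenerate divisor.
\end{lem}

\subsection{The classification.}

\begin{thm}\label{thm: main}
There is an $h_0$ with the following property. If $h\geq h_0$, then for all $g,n,m\geq0$ with $2g-2+n>0$, every dominant rational map $\cM_{g,n}\dra\cM_{h,m}$ is forgetful.
\end{thm}
\begin{proof}
Let $f\colon\cM_{g,n}\dra\cM_h$ be obtained from the given map by forgetting the $m$ points. We apply Lemma \ref{lem: forms} with $T=600$, and we take $h$ large.

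\smallskip
\noindent\emph{Step 1: the genus $g$ is large.}
Choose a family of smooth genus-$g$ curves over a smooth variety, containing the general curve. Let $X$ be its $n$th fiber power, and regard $f$ as a map on $X$. Let $C\subset X$ be a general $i$th fiber. The bundle $\Omega_X|_C$ is an extension of $K_C$ by a trivial bundle. Hence a line subsheaf of $(\Omega_X^p)^{\otimes k}|_C$ has degree at most $k\max\{0,2g-2\}$. Restricting $f^*\eta$ to $C$, we get
\begin{equation}\label{eq: fiber}
T\sum_{D\text{ degenerate}}D\cdot C\leq\max\{0,2g-2\}.
\end{equation}

If $f$ is constant on the $i$th fibers for all $i$, it factors through the moduli of $C$, and $3h-3\leq3g$. Otherwise, choose $i$ such that $f|_C$ is non-constant. We obtain a non-isotrivial smooth family over $C\setminus\Sigma$, where $\#\Sigma\leq2g/T\leq g$ by \eqref{eq: fiber}. The pair $(C,\Sigma)$ depends on at most $3g+\#\Sigma$ parameters, and by Theorem \ref{thm: PA} it determines the curve $f(C)$ up to finitely many choices. These curves sweep out a dense subset of $\cM_h$, so $3h-3\leq4g+1$.

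In both cases $g\geq(3h-4)/4$. We may therefore assume that $g$ is as large as Proposition \ref{prop: line} requires, and that $h\leq2g-2$. From now on we regard $f$ as a map on $\cC^n_g$.

\smallskip
\noindent\emph{Step 2: a degenerate divisor that dominates $\cM_g$ is a diagonal.}
Such a divisor has positive degree on the $i$th fibers for some $i$. If it is not a diagonal, this degree is at least $g-1$ by Lemma \ref{lem: degree}. Then \eqref{eq: fiber} gives $T\leq2$, a contradiction.

\smallskip
\noindent\emph{Step 3: every degenerate divisor dominates $\cM_g$.}
Suppose not. Then the preimage of some prime divisor $E\subset\cM_g$ is degenerate.

Let $U\subset\Mb_g$ be the open substack of irreducible curves, and let $X\to U$ be the $n$th fiber power of the universal curve. The stack $X$ is normal, and $X\to U$ is smooth outside codimension $2$. The logarithmic cotangent bundle $\mathcal E$ of $X$ is locally free and sits in an exact sequence
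\[
0\to\Omega_U(\log\delta)\to\mathcal E\to\omega_1\oplus\dots\oplus\omega_n\to0.
\]
Here $\omega_i$ is the relative dualizing sheaf of the $i$th factor, and we omit pullbacks. Lemma \ref{lem: forms} and normality show that $f^*\eta$ is a non-zero section of
\begin{equation}\label{eq: bundle}
(\Lambda^p\mathcal E)^{\otimes k}\otimes\mathcal O(-kT\overline E).
\end{equation}

Let $B_s\to U$ be a component of the curve of Proposition \ref{prop: line}. As the line $Z$ varies, $B_s$ moves in a smooth family $\mathcal B\to S$, and $\mathcal B\to U$ is dominant by Lemma \ref{lem: dominant}. After shrinking $S$, the reduced preimage $\Sigma\subset\mathcal B$ of the boundary is \'etale over $S$. For general $Z$, the map
\[
\Omega_U(\log\delta)|_{B_s}\to\Omega_{\mathcal B}(\log\Sigma)|_{B_s}
\]
is injective. Its target is an extension of $K_{B_s}(\Sigma)$ by a trivial bundle. So its source has a filtration whose quotients are line bundles, one of degree at most $2g(B_s)+\delta\cdot B_s$ and all the others of degree at most $0$.

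Let $Y=X\times_UB_s$, which is an integral projective variety. For general $Z$ the section $f^*\eta$ is non-zero on $Y$. The filtration just described and the exact sequence for $\mathcal E$ induce a filtration of \eqref{eq: bundle} on $Y$ with line bundle quotients. One of these quotients has a non-zero section. We obtain an effective class
\[
M+\sum_ik_i\omega_i,\qquad k_i\geq0,\qquad\sum_ik_i\leq kp,
\]
where $M$ is pulled back from $B_s$ and $\deg M\leq k\bigl(2g(B_s)+\delta\cdot B_s-T\,\overline E\cdot B_s\bigr)$.

The classes $\omega_i$ are nef, so this class has non-negative intersection with $\omega_1\cdots\omega_n$. We have
\[
M\cdot\omega_1\cdots\omega_n=(2g-2)^n\deg M,\qquad \omega_i\cdot\omega_1\cdots\omega_n=(2g-2)^{n-1}\kappa\cdot B_s.
\]
Since $p\leq3(2g-2)$ by Step 1, it follows that
\[
T\,\overline E\cdot B_s\leq2g(B_s)+\delta\cdot B_s+3\kappa\cdot B_s.
\]
(For $n=0$ this follows directly from $\deg M\geq0$.) We sum over $s$ and apply Proposition \ref{prop: line}. The result is $TgN/24\leq22gN$, that is, $T\leq528$. This contradicts $T=600$.

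\smallskip
\noindent\emph{Step 4: the map $f$ is forgetful.}
By Steps 2 and 3, no prime divisor of $\cM_{g,n}$ is degenerate. Hence $f$ is a morphism of stacks on an open substack whose complement has codimension at least $2$. The preimage of this substack in the Teichm\"uller space $\mathcal T_{g,n}$ is simply connected. So $f$ lifts to a holomorphic map from this preimage to $\mathcal T_h$, equivariant for a homomorphism of mapping class groups. Since $\mathcal T_h$ is Stein, the lift extends to all of $\mathcal T_{g,n}$ by Hartogs' theorem. As $h\leq2g-2$, Theorem \ref{thm: AAS} shows that $h=g$ and that $f$ forgets the marked points.

\smallskip
\noindent\emph{Step 5: the marked points.}
Each of the $m$ marked points of the target now defines a rational section of $\cC_g^{n+1}\to\cC^n_g$. Its closure is a prime divisor of degree $1$ on the last fibers, so it is a diagonal by Lemma \ref{lem: degree}. Thus each marked point of the target is one of the marked points of the source, which completes the proof.
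\end{proof}

\begin{cor}
Let $h\geq h_0$.
\begin{enumerate}
\item The group of birational automorphisms of $\cM_{h,m}$ is $S_m$. In particular, it is trivial for $\cM_h$.
\item If $\cM_{g,n}$ is birational to $\cM_{h,m}$, then $(g,n)=(h,m)$.
\item There is no generically finite rational map of degree $2$ from $\cM_h$ onto any variety.
\end{enumerate}
\end{cor}
\begin{proof}
A forgetful map is birational exactly when $n=m$, which gives (1) and (2). A map of degree $2$ would define a non-trivial birational involution.
\end{proof}

\subsection{Proof of the local lemma.}\label{ssec: local}
For an automorphism $\sigma$ of a stable curve $Y$, we put
\[
A(\sigma)=\dim H^0(Y,\omega_Y^2)-\operatorname{Re}\operatorname{tr}\bigl(\sigma\,|\,H^0(Y,\omega_Y^2)\bigr).
\]
For a component $W$ of the normalization of $Y$, let $P_W$ be the set of its points that lie over nodes, and let $\chi_W=2g(W)-2+\#P_W$.

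\begin{lem}\label{lem: trace}
If $\sigma$ does not restrict to the identity of $W$, then $\chi_W\leq A(\sigma)+2$.
\end{lem}
\begin{proof}
The direct sum of the spaces $V_W=H^0(W,2K_W+P_W)$ is a subrepresentation of $H^0(Y,\omega_Y^2)$. Dimension minus real trace is additive and non-negative on representations.

If $\sigma$ moves $W$, then its orbit contributes at least $\dim V_W\geq\chi_W-1$ to $A(\sigma)$. Suppose that $\sigma$ acts non-trivially on $W$. By the holomorphic Lefschetz formula, its trace on $V_W$ is a sum over the fixed points. A fixed point with cotangent eigenvalue $\xi$ contributes $\xi/(1-\xi)$ if it lies in $P_W$, and $\xi^2/(1-\xi)$ otherwise. Both numbers have real part at most $1/2$, and there are at most $2g(W)+2$ fixed points. Hence $A(\sigma)\geq\dim V_W-g(W)-1=\chi_W-2$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem: forms}]
Put $A_0=2\pi(T+1)$ and $R=42(A_0+2)$, and choose an integer $T'\geq2R^2(T+1)$. Take $h$ so large that $2h-2>A_0+2$ and that, by Theorem \ref{thm: BG}, there is a non-zero section $\eta$ of $k(13\lambda-\delta-T'\delta)$ for some $k\geq1$. This is a logarithmic $k$-canonical form on $\Mb_h$ that vanishes to order $kT'$ along the boundary.

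The pullback $f^*\eta$ is non-zero because $f$ is dominant. It is regular along every divisor that is not degenerate. It remains to bound its order along a degenerate divisor $D$.

Let $t$ be a local equation of $D$ at a general point $x$. After a base change $t=s^\nu$, the family extends to a family of stable curves. Put $\zeta=e^{2\pi i/\nu}$. The deck transformation $s\mapsto\zeta s$ lifts to this family and acts on the fiber $Y$ over $x$ by an automorphism $\sigma$. Since $D$ is degenerate, $Y$ is singular or $\sigma\neq1$. Each node of $Y$ has a local equation $uv=s^\mu$ with $\mu\geq1$. Let $\delta_x$ be the sum of the numbers $\mu/\nu$ over the nodes.

On the deformation space of $Y$, choose a frame $\theta_1,\dots,\theta_p$ of $\Omega(\log\delta)$ that consists of eigenvectors for $\sigma$. Locally $\eta=F\cdot(\theta_1\wedge\dots\wedge\theta_p)^{\otimes k}$, and the pullback of $F$ is divisible by $s^{kT'\nu\delta_x}$. The pullback of $\theta_j$ is a logarithmic form on which the deck transformation acts by $\zeta^{a_j}$, with $0\leq a_j<\nu$. The logarithmic frame given by $dt/t$ and the differentials of the other coordinates is invariant, so this pullback is divisible by $s^{a_j}$. Passing from logarithmic to ordinary forms costs at most $k$ in the order along $D$. Therefore
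\[
\operatorname{ord}_Df^*\eta\geq k\Bigl(T'\delta_x+\sum_j\frac{a_j}\nu-1\Bigr)\geq k\Bigl(T'\delta_x+\frac{A(\sigma)}{2\pi}-1\Bigr),
\]
where the second inequality uses $1-\cos y\leq y$ for $y\geq0$. If $A(\sigma)\geq A_0$, we are done.

Suppose that $A(\sigma)<A_0$. Then $Y$ is singular: otherwise $\sigma\neq1$, and Lemma \ref{lem: trace} would give $2h-2\leq A_0+2$. Choose a node, with exponent $\mu$, and let $l$ be the size of its orbit under $\sigma$. The automorphism $\sigma^{2l}$ fixes the node and both of its branches. It acts on their tangent lines by roots of unity $\xi_1,\xi_2$ with $\xi_1\xi_2=\zeta^{\pm2l\mu}$.

If $\sigma$ is the identity on the component $W$ that contains a branch, the corresponding $\xi_j$ is $1$. Otherwise $\chi_W\leq A_0+2$ by Lemma \ref{lem: trace}. Hurwitz's bound for $(W,P_W)$ then shows that $\xi_j$ has order at most $42\chi_W\leq R$. Hence $2l\mu/\nu$ is a positive rational number with denominator at most $R^2$. All nodes in the orbit have the same exponent, so $\delta_x\geq l\mu/\nu\geq1/(2R^2)$. It follows that $T'\delta_x\geq T+1$, and again $\operatorname{ord}_Df^*\eta\geq kT$.
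\end{proof}

\subsection{Comparison with earlier work.}
The weights and edge lengths of Construction \ref{const: weights} are one-dimensional counterparts of the standard weight and the source map of \cite{Rob}, which builds on \cite{CMR}. Our cycles come from algebraic curves, so we do not need the balancing theorem of loc.\ cit.

Testing divisors against Hurwitz curves with a moving branch point is an idea of Harris and Morrison \cite{HMo}, who use simply branched covers. For such covers, formulas like \eqref{eq: lambda} are proved in \cite{KKZ,GK}. Linear families of branch points, as in section 3.3, underlie \cite{ELSV}. The logarithm in Proposition \ref{prop: log} comes from the total ramification point, and our argument uses it. Pandharipande's bound $\beta_0\leq\alpha(g+4)/60$ from \cite{Pan} would not make the last estimate in Proposition \ref{prop: line} positive.

The proof of Lemma \ref{lem: forms} is a Reid--Tai argument in the manner of \cite{HMu}. Small slopes and such local estimates are also combined in \cite{CG}, to show that the covering genus of $\cM_h$ grows at least linearly. Step 1 above is a statement of the same kind, and we do not claim it as new.

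Finally, both hypotheses of Theorem \ref{thm: main} are needed. Some lower bound on $h$ is forced by the rationality of $\cM_h$ in low genus. Dominance cannot be dropped, as Farkas' maps given by Brill--Noether curves show \cite{Far}. We have not made $h_0$ explicit, and the theorem leaves open the finitely many genera $h<h_0$ in which $\cM_h$ is of general type.

\end{document}
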